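\documentclass[11pt, leqno, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\detp}{\operatorname{det}_{+}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pf}{\mathcal{P}}

\begin{document}

\title[Sharp isoperimetric and eigenvalue estimates]
{Sharp isoperimetric and eigenvalue estimates for minimal submanifolds
of Cartan--Hadamard $4$-manifolds and of $\HH^m\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}


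\begin{abstract}
We prove the Euclidean isoperimetric inequality, with its optimal
constant, for compact minimal submanifolds of any Cartan--Hadamard
manifold of dimension at most $4$, and for compact minimal
hypersurfaces of $\HH^m\times\R$ in every dimension. Nothing is assumed
about stability, topology or the number of boundary components. The
inequality follows from a sharp Michael--Simon inequality, in which
equality holds only for flat totally geodesic balls. As an application,
we obtain the Faber--Krahn bound for the first Dirichlet eigenvalue of
these submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that minimal submanifolds of certain
nonpositively curved spaces satisfy the isoperimetric inequality of
Euclidean space, with the same constant. The ambient space can be an
arbitrary Cartan--Hadamard manifold of dimension at most $4$. For
hypersurfaces, it can also be $\HH^m\times\R$, with $m$ arbitrary. We
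deduce optimal lower bounds for the first Dirichlet eigenvalue in terms
of the volume.

\medskip

We use the following notation. A Cartan--Hadamard manifold is a
complete, simply connected Riemannian manifold with nonpositive
sectional curvature. For an immersed submanifold $M^m$, we write $A$ for
the vector-valued second fundamental form, $\vec H=\tr A$ for the
unnormalized mean curvature vector, and $\nu$ for the outer unit
conormal along $\partial M$. Volumes are denoted by $|\cdot|$, and
$\omega_m$ is the volume of the unit ball of $\R^m$.

\medskip

In Section \ref{s-sub}, we prove the main result (Theorem \ref{T-main}).
\emph{Let $N=N_0\times\R^l$, $l\ge0$, where $N_0$ is either a
Cartan--Hadamard manifold of dimension at most $4$ or a real hyperbolic
space. Let $M^m\looparrowright N$ be compact, with $m\ge2$ and
codimension at most $2$. Then every smooth function $f>0$ on $M$
satisfies}
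\begin{equation}\label{E-ms}
\int_M\sqrt{|\nabla f|^2+f^2|\vec H|^2}+\int_{\partial M}f
\ \ge\ m\,\omega_m^{1/m}\Big(\int_M f^{\frac m{m-1}}\Big)^{\frac{m-1}m}.
\end{equation}
The codimension condition is automatic when $\dim N\le4$. In particular,
\emph{every compact minimal surface in a Cartan--Hadamard manifold of
dimension $3$ or $4$ satisfies $|\partial M|^2\ge4\pi|M|$.}

\medskip

Inequality \eqref{E-ms} is due to Brendle when $N$ is Euclidean
\cite{Br21}. He also extended it to nonnegative curvature, with a
constant depending on the asymptotic volume ratio \cite{Br23}. In
nonpositive curvature, Hoffman and Spruck \cite{HS74} proved it with a
smaller constant. For minimal surfaces, the sharp inequality was known
under restrictions on the boundary, for instance when it has at most two
components (Choe and Gulliver \cite{CG92}, Choe \cite{Ch99}). In
codimension $0$, \eqref{E-ms} contains the theorems of Kleiner
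\cite{Kl92} and Croke \cite{Cr84}. The Cartan--Hadamard conjecture has
recently been treated in higher dimensions \cite{CGW26,OA26a}, as has the
sharp filling inequality \cite{OA26b}. These results concern domains and
area-minimizing submanifolds. Sharp $L^2$ versions of the Michael--Simon
inequality appear in \cite{CM26,OA26a}. None of these works gives the
sharp isoperimetric inequality on a minimal submanifold which is not
area-minimizing.

\medskip

In Section \ref{s-cvx}, we prove the estimate behind \eqref{E-ms}.
Brendle's argument touches a function on $M$ from below by affine
functions, which are not available in $N$. We replace them by a single
convex function $w$, obtained from a Monge--Amp\`ere equation, and we
bound $\det\Hess w$ from below in the mean. In dimension $4$, the
Chern--Gauss--Bonnet formula gives such a bound up to two curvature
terms. The first has the right sign, while the Euler integrand does not.
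The main observation is that the first term dominates the second wherever
$\det\Hess w$ is large. We then use the Monge--Amp\`ere equation to make
this determinant large on the set where the gradient of $w$ is small.

\medskip

In Section \ref{s-ap}, we give applications to eigenvalues. They
complement the estimates of B\'erard, Castillon and Cavalcante \cite{BCC}
for hypersurfaces in $\HH^m\times\R$, which were the starting point of
this work. Section \ref{s-pc} contains the local computations.

\section{Preliminary computations}\label{s-pc}

Let $N^n$, $n\ge2$, be a Cartan--Hadamard manifold, with distance $d$
and base point $o$. We say that a function $U$ on $N$ is
\emph{superlinear} if $U(z)/d(o,z)\to+\infty$ as $z\to\infty$. A smooth
function $w$ is \emph{admissible} if it is superlinear and $\Hess w>0$
everywhere. Such a function has exactly one critical point $z_0$, and
$|\nabla w|\to\infty$ at infinity. We put
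$$W=\Hess w,\qquad \xi=|\nabla w|^2 .$$
A \emph{weight} is a continuous function $\psi\ge0$ on $[0,\infty)$ with
compact support. We put
$$I_n(\psi)=\int_{\R^n}\psi(|y|^2)\,dy
=\frac{|\Sp^{n-1}|}2\int_0^\infty t^{\frac n2-1}\psi(t)\,dt .$$

Let $(e_i)$ be an oriented orthonormal frame, with coframe $(\theta^i)$
and volume form $dv$. Let
$\Omega_{ij}=\frac12R_{ijkl}\,\theta^k\theta^l$ be the curvature forms,
with the convention that $R_{ijij}=K_{ij}$ is the sectional curvature.
Repeated indices are summed, except in $R_{ijij}$, and wedge signs are
mostly omitted. Let $p_i$ be the components of $\nabla w$, and let $D$ be
the exterior covariant derivative. Then
$$\pi_i:=Dp_i=W_{ij}\theta^j,\qquad D\pi_i=\Omega_{ij}p_j,\qquad
D\Omega_{ij}=0,\qquad d\xi=2p_i\pi_i .$$
Following Chern \cite{Ch44}, consider the forms
$$\Pi=\epsilon^{i_1\dots i_n}p_{i_1}\pi_{i_2}\cdots\pi_{i_n},\qquad
E=\epsilon^{i_1\dots i_n}\pi_{i_1}\cdots\pi_{i_n}=n!\,\det W\,dv .$$
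They do not depend on the frame. At a point other than $z_0$, choose the
frame so that $\nabla w=\sqrt\xi\,e_1$. We find
$$d\xi\wedge\Pi=\frac{2\xi}n\,E,\qquad d\Pi=E-(n-1)\,\xi\,X,$$
where
$X=\epsilon^{1i_2\dots i_n}\Omega_{1i_2}\pi_{i_3}\cdots\pi_{i_n}$.
Given a weight $\psi$, let
$$\alpha(t)=-\frac n2\,t^{-n/2}\int_t^\infty\tau^{\frac n2-1}\psi(\tau)\,d\tau\ \le0 .$$
Then $\alpha+\frac{2t}n\alpha'=\psi$, and therefore
\begin{equation}\label{E-d1}
d\big(\alpha(\xi)\Pi\big)=\psi(\xi)E-(n-1)\,\alpha(\xi)\,\xi\,X
\quad\text{on }N\setminus\{z_0\}.
\end{equation}
The form $\alpha(\xi)\Pi$ vanishes outside a compact subset of $N$. In
normal coordinates at $z_0$, we have $\nabla w=W(z_0)z+O(|z|^2)$ with
$W(z_0)>0$. Hence the integral of $\xi^{-n/2}\Pi$ over
$\partial B(z_0,r)$ tends to $(n-1)!\,|\Sp^{n-1}|$ as $r\to0$. By Stokes'
formula,
\begin{equation}\label{E-d2}
\lim_{r\to0}\int_{N\setminus B(z_0,r)}d\big(\alpha(\xi)\Pi\big)=n!\,I_n(\psi).
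\end{equation}

\begin{lemma}\label{L-hyp}
If $N=\HH^n$, then $\int_N\psi(\xi)\det W\ge I_n(\psi)$ for every
admissible $w$ and every weight $\psi$.
\end{lemma}

\begin{proof}
Here $\Omega_{ij}=-\theta^i\theta^j$, so that
$X=-(n-2)!\,\sigma_{n-2}(W')\,dv$. In this formula $W'>0$ is the
restriction of $W$ to $e_1^\perp$, and $\sigma_{n-2}$ is the elementary
symmetric function. Since $\alpha\le0$, the last term of \eqref{E-d1},
with its sign, is nonpositive. We conclude with \eqref{E-d2}.
\end{proof}

Assume now that $n=4$. Define a function $\Pf$ on $N$, a constant
multiple of the Euler integrand, by
$\epsilon^{ijkl}\Omega_{ij}\Omega_{kl}=32\,\Pf\,dv$. In a frame which
diagonalizes $W$, with eigenvalues $\lambda_i$, let
$$s=-\sum_{i<j}\frac{K_{ij}}{\lambda_i\lambda_j}\ \ge0 .$$
Finally, let
$$\Psi_1(t)=\int_t^\infty\psi(\tau)\,d\tau,\qquad
\Psi_2(t)=\int_t^\infty(\tau-t)\psi(\tau)\,d\tau .$$
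The next identity is a form of the Chern--Gauss--Bonnet formula, in the
spirit of Mathai and Quillen \cite{MQ86}.

\begin{lemma}\label{L-gb}
If $n=4$, then for every admissible $w$ and every weight $\psi$,
\begin{equation}\label{E-gb}
\int_N\Big(\psi(\xi)\det W-\tfrac12\Psi_1(\xi)\,s\det W+\Psi_2(\xi)\,\Pf\Big)
=I_4(\psi).
\end{equation}
\end{lemma}

\begin{proof}
Let
$$\Pi_1=\epsilon^{ijkl}\Omega_{ij}p_k\pi_l,\qquad
E_1=\epsilon^{ijkl}\Omega_{ij}\pi_k\pi_l,\qquad
E_2=\epsilon^{ijkl}\Omega_{ij}\Omega_{kl}.$$
Take $\nabla w=\sqrt\xi\,e_1$, and sort the terms according to the
position of the index $1$. This gives
$E_1=2X+2\epsilon^{ij1l}\Omega_{ij}\pi_1\pi_l$ and
$E_2=4\epsilon^{ij1l}\Omega_{ij}\Omega_{1l}$. It follows that
$$d\xi\wedge\Pi_1=\xi\,(E_1-2X),\qquad d\Pi_1=E_1-\tfrac14\xi E_2 .$$
We have $\alpha=-2(\Psi_2+t\Psi_1)/t^2$. The function $\beta=-3\Psi_2/t$
satisfies $\beta'=-\frac32\alpha$ and $\beta-\frac32t\alpha=3\Psi_1$.
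When we add $d(\beta(\xi)\Pi_1)$ to \eqref{E-d1}, the terms in $X$
cancel, and we obtain
$$d\big(\alpha(\xi)\Pi+\beta(\xi)\Pi_1\big)
=\psi(\xi)E+3\Psi_1(\xi)E_1+\tfrac34\Psi_2(\xi)E_2 .$$
The form $\beta(\xi)\Pi_1$ is $O(r^{-1})$ on $\partial B(z_0,r)$, so it
does not contribute to the limit \eqref{E-d2}. In a frame which
diagonalizes $W$, we have $E_1=-4s\det W\,dv$. Division by $24$ gives
\eqref{E-gb}.
\end{proof}

\begin{lemma}\label{L-alg}
There is a universal constant $C_0$ such that, in dimension $4$,
\begin{equation}\label{E-alg}
|\Pf|\le C_0\,s^2\det W .
\end{equation}
\end{lemma}

\begin{proof}
The algebraic curvature tensors $T$ on $\R^4$ with nonpositive sectional
curvature form a closed cone. The scalar curvature is a positive multiple
of the average of the sectional curvatures, so it vanishes on this cone
only at $T=0$. By compactness, $|T|\le C\,|\sum_{i<j}T_{ijij}|$ on the
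cone. Since $\Pf$ is quadratic in the curvature,
$|\Pf(T)|\le C_0(\sum_{i<j}T_{ijij})^2$.

We apply this to
$T_{ijkl}=R_{ijkl}/\sqrt{\lambda_i\lambda_j\lambda_k\lambda_l}$. This is
the tensor $R$ written in the basis $e_i/\sqrt{\lambda_i}$, so it belongs
to the cone, and $\sum_{i<j}T_{ijij}=-s$. Each of the four indices occurs
exactly twice in every monomial of $\Pf$. Hence $\Pf(T)=\Pf(R)/\det W$.
\end{proof}

We also need the following existence theorem of B.~Guan \cite{Gu98}; see
\cite{GL96} for an earlier version.

\begin{theorem}[Guan]\label{T-guan}
Let $B$ be a compact Riemannian manifold with nonempty smooth boundary,
and let $F(z,t,p)>0$ be a smooth function of $z\in B$, $t\in\R$ and
$p\in T_zB$. Assume that $\underline w\in C^\infty(B)$ satisfies
$\Hess\underline w>0$ and
$\det\Hess\underline w\ge F(z,\underline w,\nabla\underline w)$. Then
there exists $w\in C^\infty(B)$ such that $\Hess w>0$,
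$\det\Hess w=F(z,w,\nabla w)$, and $w=\underline w$ on $\partial B$.
\end{theorem}

\section{Convex functions on Cartan--Hadamard manifolds}\label{s-cvx}

We say that a Cartan--Hadamard manifold $N^n$ has \emph{property} (G) if
\begin{equation}\tag{G}
\int_N\psi(|\nabla w|^2)\det\Hess w\ \ge\ I_n(\psi)
\end{equation}
for every admissible function $w$ and every weight $\psi$. In $\R^n$ this
is an equality, by the change of variables $y=\nabla w$.

\subsection{An approximation lemma}

Let $U$ be a locally Lipschitz, superlinear function on $N$. We call
$h\ge0$ a \emph{majorant} for $U$ if
$$\det\Hess\varphi(z)\le h(z)$$
whenever $\varphi$ is $C^2$ near $z$, $\Hess\varphi(z)\ge0$, and
$U-\varphi$ has a local minimum at $z$. We fix a closed ball
$B=\overline B(o,\rho)$ so large that
\begin{equation}\label{E-ball}
c:=\min_{\partial B}U>U(o)+\rho .
\end{equation}
This ball depends only on $U$. The exponential penalization used below is
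borrowed from Berman's construction of plurisubharmonic envelopes
\cite{Be19}.

\begin{lemma}\label{L-app}
Let $h\in C^\infty(B)$ be a positive majorant for $U$ in the interior of
$B$. Let $\Theta\ge0$ be a smooth bounded function on $[0,\infty)$. Then
there exist admissible functions $w_j$ on $N$ with the following
properties, where $\xi_j=|\nabla w_j|^2$.
\begin{enumerate}
\item The set $\{\xi_j\le1\}$ is contained in $B$, and
$\det\Hess w_j\ge\Theta(\xi_j)$ on this set.
\item For every weight $\psi$ supported in $[0,1]$,
$$\limsup_{j\to\infty}\int_N\psi(\xi_j)\big(\det\Hess w_j-\Theta(\xi_j)\big)
\le\int_B\psi(|\nabla U|^2)\,h .$$
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{1. The equation.} Choose $U_j\in C^\infty(B)$ with
$U-j^{-2}\le U_j\le U$, and consider the problem
\begin{equation}\label{E-ma}
\det\Hess w=\Theta(|\nabla w|^2)+h\,e^{j(w-U_j)}\ \text{ in }B,\qquad
w=c\ \text{ on }\partial B .
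\end{equation}
Let $r=d(o,\cdot)$ and $\underline w=c+C(r^2-\rho^2)$. We have
$\underline w\le U$ on $B$ as soon as $C\rho$ exceeds the Lipschitz
constant of $U|_B$. The right-hand side of \eqref{E-ma}, evaluated at
$\underline w$, is then at most $\sup\Theta+e\max h$. On the other hand,
the eigenvalues of $\Hess\underline w$ are at least $2C$, because the
curvature is nonpositive. Thus $\underline w$ is a subsolution for $C$
large. Theorem \ref{T-guan} gives a smooth solution $w_j$ with
$\Hess w_j>0$.

We claim that $w_j\le U$. This holds on $\partial B$. At an interior
point $z$ where $w_j-U$ has a positive maximum, \eqref{E-ma} would give
$\det\Hess w_j(z)>h(z)$, which contradicts the definition of a majorant.
The functions $k_j=h\,e^{j(w_j-U_j)}$ therefore satisfy
\begin{equation}\label{E-kj}
0<k_j\le e^{1/j}\,h\,e^{j(w_j-U)}\le e^{1/j}h .
\end{equation}

\textbf{2. The limit.} Let $z$ be an interior point of $B$ at which $U$
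is differentiable. Along a subsequence on which $U(z)-w_j(z)$ stays away
from $0$, we have $k_j(z)\to0$. Consider instead a subsequence on which
$w_j(z)\to U(z)$. For $v\in T_zN$ and small $t>0$, convexity gives
$$w_j(z)+t\langle\nabla w_j(z),v\rangle\le w_j(\exp_ztv)\le U(\exp_ztv).$$
Letting $j\to\infty$ and then $t\to0$, we obtain
$\limsup\langle\nabla w_j(z),v\rangle\le\langle\nabla U(z),v\rangle$ for
every $v$. Hence $\nabla w_j(z)\to\nabla U(z)$. From the two cases,
$$\limsup_{j\to\infty}\psi(|\nabla w_j|^2)\,k_j\le\psi(|\nabla U|^2)\,h
\quad\text{almost everywhere in }B .$$
By \eqref{E-kj} and Fatou's lemma, the same inequality holds for the
integrals over $B$.

\textbf{3. Extension to $N$.} By convexity along rays and \eqref{E-ball},
we have $\partial_rw_j\ge(c-w_j(o))/\rho>1$ on $\partial B$. Hence
$\partial_rw_j>1$ on some annulus $\{\rho'\le r\le\rho\}$ with $\rho'>0$.
Let $q=c+1+C'(r^2-\rho^2)$. Choose $C'$ so large that $q<w_j-1$ on
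$\{r=\rho'\}$ and $\partial_rq>1$ on $\{r\ge\rho'\}$. Let $\mu(a,b)$ be a
regularized maximum: $\mu$ is smooth, convex and nondecreasing in each
variable, $\partial_a\mu+\partial_b\mu=1$, and $\mu(a,b)=\max(a,b)$ for
$|a-b|\ge\frac12$. Replace $w_j$ by $\mu(w_j,q)$ on the annulus, and
extend it by $q$ outside $B$. The new function is admissible, and its
radial derivative exceeds $1$ on $\{r\ge\rho'\}$. So the set
$\{\xi_j\le1\}$ is unchanged, and \eqref{E-ma} still holds on it. Both
assertions follow.
\end{proof}

\subsection{Manifolds with property (G)}

\begin{proposition}\label{P-four}
Every Cartan--Hadamard manifold of dimension $4$ has property
{\rm(G)}.
\end{proposition}

\begin{proof}
Let $U$ be admissible. The function $|\nabla U|^2$ is proper, and it has
no critical point where it is positive. By the coarea formula, there is a
continuous function $\gamma_U$ on $(0,\infty)$ such that
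$$\int_N\psi(|\nabla U|^2)\det\Hess U=\int_0^\infty\psi(t)\gamma_U(t)\,dt$$
for every weight $\psi$. Since $I_4(\psi)=\pi^2\int t\,\psi(t)\,dt$, we
have to show that $\gamma_U(t)\ge\pi^2t$. We have
$\gamma_U(t)=t\,\gamma_{U/\sqrt t}(1)$, so it suffices to treat $t=1$.

Let $B$ be as in \eqref{E-ball}, and let $P=\max_B|\Pf|$. For
$0<\delta<\frac12$, choose a weight $\psi$ supported in $[1-\delta,1]$
with $\int\psi=1$. Then
$$\Psi_1=1\ \text{ on }[0,1-\delta],\qquad 0\le\Psi_2(t)\le(1-t)_+ .$$
Choose a smooth function $\Theta\ge0$ such that
$$\Theta=4C_0P\ \text{ on }[0,1-2\delta],\qquad
\Theta=0\ \text{ on }[1-\delta,\infty).$$
Apply Lemma \ref{L-app} with the majorant $h=\det\Hess U$, and write
\eqref{E-gb} for $w=w_j$. The integrand vanishes outside
$\{\xi_j\le1\}\subset B$.

On $\{\xi_j\le1-2\delta\}$ we have $\det W\ge4C_0P$. There,
\eqref{E-alg} gives
$$\tfrac12\Psi_1\,s\det W
=\tfrac12\sqrt{s^2\det W}\,\sqrt{\det W}
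\ \ge\ \sqrt{|\Pf|\,P}\ \ge\ \Psi_2\,\Pf .$$
On $\{1-2\delta\le\xi_j\le1\}$ we have $s\ge0$ and
$\Psi_2\Pf\le2\delta P$. Finally, $\psi\,\Theta\equiv0$. Hence
\eqref{E-gb} implies
$$I_4(\psi)\le\int_N\psi(\xi_j)\big(\det\Hess w_j-\Theta(\xi_j)\big)+2\delta P|B| .$$
Letting $j\to\infty$, we obtain
$$\pi^2\int t\,\psi(t)\,dt\le\int\psi(t)\gamma_U(t)\,dt+2\delta P|B| .$$
Neither $B$ nor $P$ depends on $\delta$. Letting $\delta\to0$ gives
$\gamma_U(1)\ge\pi^2$.
\end{proof}

\begin{proposition}\label{P-prod}
If $N$ has property {\rm(G)}, then so does $N\times\R$.
\end{proposition}

\begin{proof}
Let $w(z,t)$ be admissible on $N\times\R$. For $z\in N$ and $y\in\R$, the
function $t\mapsto w(z,t)-yt$ has a unique minimum point $t=\tau(z,y)$,
which is nondegenerate. The map $(z,y)\mapsto(z,\tau(z,y))$ is a
diffeomorphism of $N\times\R$, with Jacobian $1/w_{tt}$. Let $w^y(z)$ be
the minimum value. The function $w^y$ is smooth and superlinear. With the
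derivatives of $w$ taken at $(z,\tau(z,y))$, we have
$$w_t=y,\qquad\nabla w^y=\nabla_zw,\qquad
\Hess w^y=\Hess_zw-\frac{d_zw_t\otimes d_zw_t}{w_{tt}} .$$
The last expression is a Schur complement of $\Hess w$. Hence $w^y$ is
admissible, and $\det\Hess w=w_{tt}\det\Hess w^y$. Therefore
$$\int_{N\times\R}\psi(|\nabla w|^2)\det\Hess w
=\int_\R\Big(\int_N\psi(|\nabla w^y|^2+y^2)\det\Hess w^y\Big)dy .$$
By (G), the right-hand side is at least
$\int_\R I_n\big(\psi(\cdot+y^2)\big)\,dy=I_{n+1}(\psi)$.
\end{proof}

Together with Lemma \ref{L-hyp}, these two propositions give the
following.

\begin{corollary}\label{C-G}
Property {\rm(G)} holds for $N_0\times\R^l$, $l\ge0$, whenever $N_0$ is a
Cartan--Hadamard $4$-manifold or a real hyperbolic space.
\end{corollary}

\subsection{An Alexandrov--Bakelman--Pucci estimate}

\begin{proposition}\label{P-abp}
Assume that $N^n$ has property {\rm(G)}. Let $U$ be locally Lipschitz and
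superlinear, and let $h:N\to[0,\infty)$ be an upper semicontinuous
majorant for $U$. Then, for every weight $\psi$ supported in $[0,1]$,
$$\int_N\psi(|\nabla U|^2)\,h\ \ge\ I_n(\psi).$$
\end{proposition}

\begin{proof}
On the ball $B$, the function $h$ is the decreasing limit of smooth
positive functions $h_i$, which are again majorants. Apply Lemma
\ref{L-app} to $h_i$ with $\Theta=0$, and apply (G) to the functions
$w_j$. This gives $I_n(\psi)\le\int_B\psi(|\nabla U|^2)h_i$. Now let
$i\to\infty$.
\end{proof}

\noindent\textbf{Remark.} Let $K\subset N$ be a compact convex domain with
smooth boundary. Taking $U=d(\cdot,K)^2/2\ep$ and letting $\ep\to0$, one
sees that the total Gauss--Kronecker curvature of $\partial K$ is at
least $|\Sp^{n-1}|$. Thus (G) is a functional version of the total
curvature inequality, on which Kleiner's proof \cite{Kl92} is based. The
Chern--Gauss--Bonnet formula has been applied to that inequality by
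Ghomi, under nullity or pinching assumptions \cite{Gh26a,Gh26b}.

\section{Submanifolds of codimension at most two}\label{s-sub}

For a symmetric bilinear form $S$, let $\detp S$ be the product of the
positive parts of its eigenvalues. This is a continuous function of $S$.
Given a function $u$ on a submanifold $M$, and a normal vector $y$ at
$x\in M$, we put
$$S(x,y)=\Hess_Mu-\langle A,y\rangle .$$

\begin{proposition}\label{P-sub}
Let $M^m\looparrowright N^{m+2}$ be compact, where $N$ has property
{\rm(G)}. Let $u\in C^2(M)$ satisfy $\partial_\nu u\ge1$ on $\partial M$.
Then
\begin{equation}\label{E-sub}
\int_{\{|\nabla u|<1\}}\int_{\Sp_x}
\detp S\Big(x,\sqrt{1-|\nabla u|^2}\;\vartheta\Big)\,d\vartheta\,dx
\ \ge\ 2\pi\,\omega_m ,
\end{equation}
where $\Sp_x$ is the unit circle of the normal plane at $x$.
\end{proposition}

\begin{proof}
For $0<\ep\le1$, define a locally Lipschitz, superlinear function on $N$
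by
$$U(z)=\min_{x\in M}\Big(u(x)+\frac{d(x,z)^2}{2\ep}\Big).$$
A point $x$ which realizes the minimum is called a minimizer for $z$.
Below, $C$ and $C_1$ are constants independent of $\ep$.

\textbf{1. First order.} Let $x$ be a minimizer for $z$, and let
$p=\ep^{-1}\exp_x^{-1}z$. Assume that $|p|<1$. If $x$ belonged to
$\partial M$, minimality would give
$\partial_\nu u-\langle p,\nu\rangle\le0$, which is impossible. So $x$ is
an interior point, and the tangential part of $p$ is $\nabla u(x)$. Thus
$$z=\Phi(x,y):=\exp_x\big(\ep(\nabla u(x)+y)\big),$$
where $y=p^\perp$, and $(x,y)$ belongs to the subset
$\mathcal T=\{|\nabla u|^2+|y|^2<1\}$ of the normal bundle. The map
$\Phi$ is $C^1$. Up to parallel transport, its differential sends the
horizontal lift of a unit vector $v\in T_xM$ to $v+O(\ep)$, and a unit
vertical vector $\eta$ to $\ep\eta+O(\ep^2)$. Hence, uniformly on
$\mathcal T$,
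\begin{equation}\label{E-jac}
|\operatorname{Jac}\Phi|=\ep^2\big(1+O(\ep)\big).
\end{equation}

\textbf{2. Second order.} Keep the same $x$ and $z$. Assume that
$U-\varphi$ has a local minimum at $z$, and that $\Hess\varphi(z)\ge0$.
Then the function
$$(x',z')\longmapsto u(x')+\frac{d(x',z')^2}{2\ep}-\varphi(z')$$
on $M\times N$ has a local minimum at $(x,z)$. Identify $T_zN$ with
$T_xN$ by parallel transport. We apply the second variation formula for
the energy to the vector field which interpolates linearly between $v$
and $v'$. It shows that the Hessian of $d^2/2$ on $N\times N$, evaluated
on $(v,v')$, is at most $|v-v'|^2+C\ep^2(|v|^2+|v'|^2)$. Restricting the
first variable to $M$ adds the term $-\ep\langle A(v,v),y\rangle$. For
$v\in T_xM$ and $v'\in T_zN$, we therefore have
$$\Hess\varphi(v',v')\le S(x,y)(v,v)+\frac{|v-v'|^2}\ep
+C\ep\big(|v|^2+|v'|^2\big).$$
Take for $v$ the tangential part of $v'$. We see that $\Hess\varphi(z)$
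is bounded above by the block diagonal form with blocks $S(x,y)+2C\ep$ on
$T_xM$ and $\ep^{-1}+2C\ep$ on the normal plane. As
$\Hess\varphi(z)\ge0$, it follows that
\begin{equation}\label{E-det}
\det\Hess\varphi(z)\le\ep^{-2}\big(\detp S(x,y)+C_1\ep\big).
\end{equation}

\textbf{3. A majorant.} Without any assumption on $|p|$, we still have
$\Hess\varphi\le\Hess\big(d(x,\cdot)^2/2\ep\big)$ at $z$. Hence
$\det\Hess\varphi(z)\le b(z)$ for some continuous function $b$ on $N$,
which may depend on $\ep$. We can assume that $b$ exceeds the right-hand
side of \eqref{E-det} for all $x\in M$ and $|y|\le1$. On $M\times N$,
define
$$J(x,z)=\begin{cases}
\ep^{-2}\big(\detp S(x,p^\perp)+C_1\ep\big)&\text{if }d(x,z)<\ep,\\
b(z)&\text{otherwise.}\end{cases}$$
This function is upper semicontinuous. Let $h(z)$ be the maximum of
$J(x,z)$ over the minimizers $x$ for $z$. Since $M$ is compact and the
set of such pairs $(x,z)$ is closed, $h$ is upper semicontinuous. By the
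above, $h$ is a majorant for $U$.

\textbf{4. Integration.} Let $\psi$ be a weight supported in $[0,1]$. At
a point $z$ where $U$ is differentiable, every minimizer satisfies
$|p|=|\nabla U(z)|$. If $\psi(|\nabla U(z)|^2)\neq0$, there is therefore
some $(x,y)\in\mathcal T$ with $z=\Phi(x,y)$,
$|\nabla U(z)|^2=|\nabla u(x)|^2+|y|^2$, and $h(z)$ equal to the
right-hand side of \eqref{E-det}. Proposition \ref{P-abp}, the area
formula and \eqref{E-jac} give
$$I_{m+2}(\psi)\le\big(1+O(\ep)\big)\int_{\mathcal T}
\psi(|\nabla u|^2+|y|^2)\big(\detp S(x,y)+C_1\ep\big)\,dy\,dx .$$
Let $\ep\to0$, and use polar coordinates in the normal planes. Since
$|\Sp^{m+1}|=2\pi\omega_m$, we obtain
$$2\pi\omega_m\int_0^1t^{m/2}\psi(t)\,dt\le\int_0^1\psi(t)Q(t)\,dt ,$$
where
$$Q(t)=\int_{\{|\nabla u|^2<t\}}\int_{\Sp_x}
\detp S\Big(x,\sqrt{t-|\nabla u|^2}\;\vartheta\Big)\,d\vartheta\,dx .$$
The function $Q$ is left continuous, by dominated convergence. Letting
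$\psi$ concentrate at $t=1$ gives $Q(1)\ge2\pi\omega_m$.
\end{proof}

We can now prove the main result. The choice of the function $u$, and the
deduction of \eqref{E-ms} from \eqref{E-sub}, are those of Brendle
\cite{Br21}, who built on an argument of Cabr\'e \cite{Ca08}.

\begin{theorem}\label{T-main}
Let $N=N_0\times\R^l$, $l\ge0$, where $N_0$ is a Cartan--Hadamard
manifold of dimension at most $4$ or a real hyperbolic space. Let
$M^m\looparrowright N$, $m\ge2$, be a compact immersed submanifold of
codimension at most $2$, with possibly empty boundary. Then \eqref{E-ms}
holds for every smooth function $f>0$ on $M$. Equality holds if and only
if $f$ is constant and $M$ is totally geodesic and isometric to a
Euclidean ball.
\end{theorem}

\begin{proof}
After multiplying $N$ by $\R$ or $\R^2$, we can assume that the
codimension is exactly $2$. Then $\dim N\ge4$, and $N$ has property (G)
by Corollary \ref{C-G}. Since $t\mapsto t^{(m-1)/m}$ is strictly
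subadditive, we can assume that $M$ is connected, both for the inequality
and for the equality case.

The left-hand side of \eqref{E-ms} is positive, because $N$ contains no
closed minimal submanifold. Multiplying $f$ by a constant, we can assume
that it equals $m\int_Mf^{m/(m-1)}$. We then have to prove that
$\int_Mf^{m/(m-1)}\ge\omega_m$. With this normalization, the Neumann
problem
$$\dv(f\nabla u)=mf^{\frac m{m-1}}-\sqrt{|\nabla f|^2+f^2|\vec H|^2}
\ \text{ in }M,\qquad\partial_\nu u=1\ \text{ on }\partial M,$$
has a solution. It is of class $C^2$ up to the boundary, as the
right-hand side is Lipschitz. If $|\nabla u|^2+|y|^2=1$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{E-tr}
f\tr S(x,y)=\dv(f\nabla u)-\langle\nabla f,\nabla u\rangle
-f\langle\vec H,y\rangle\le mf^{\frac m{m-1}} .
\end{equation}
By the arithmetic-geometric mean inequality, $\detp S\le f^{m/(m-1)}$.
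Now \eqref{E-sub} gives
$$\omega_m\le\int_{\{|\nabla u|<1\}}f^{\frac m{m-1}}\le\int_Mf^{\frac m{m-1}} ,$$
which proves \eqref{E-ms}.

Assume that equality holds. Then $\{|\nabla u|<1\}$ has full measure. By
continuity, at each of its points and for each $\vartheta\in\Sp_x$,
equality holds in the arithmetic-geometric mean inequality and in
\eqref{E-tr}. Thus $S=f^{1/(m-1)}g$, where $g$ is the metric of $M$.
Comparing $\vartheta$ with $-\vartheta$, we get $A=0$ and
$\Hess_Mu=f^{1/(m-1)}g$. Equality in \eqref{E-tr} then reads
$-\langle\nabla f,\nabla u\rangle=|\nabla f|$, which forces $\nabla f=0$.
By density, $M$ is totally geodesic, $f$ is constant, $\Hess_Mu=\kappa g$
for some constant $\kappa>0$, and $|\nabla u|\le1$. In particular,
$\nabla u=\nu$ on $\partial M$.

The flow of $-\nabla u$ preserves $M$. Its orbits are reparametrized
geodesics, and they converge to critical points of $u$. These are
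nondegenerate minima, so there is only one, say $x_0$. Along a unit speed
geodesic issued from $x_0$, we have $|\nabla u|=\kappa t$. Hence
$\exp_{x_0}$ maps the closed ball of radius $1/\kappa$ diffeomorphically
onto $M$, and $u=u(x_0)+\kappa r^2/2$, where $r$ is the distance to
$x_0$. The equation $\Hess_M(r^2/2)=g$ shows that this map is an
isometry. The converse is clear.
\end{proof}

\begin{corollary}\label{C-iso}
Let $M^m$, $m\ge2$, be a compact minimal submanifold of a
Cartan--Hadamard manifold of dimension at most $4$, or a compact minimal
hypersurface of $\HH^m\times\R$. Then
\begin{equation}\label{E-iso}
|\partial M|\ge m\,\omega_m^{1/m}\,|M|^{\frac{m-1}m},
\end{equation}
with equality if and only if $M$ is a totally geodesic Euclidean ball.
\end{corollary}

\noindent\textbf{Remarks.} (i) The constant cannot be improved in any
ambient space, as small geodesic balls of $M$ show. In $\HH^2\times\R$,
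equality is attained for every value of the area, by the round discs in
vertical planes. (ii) The proof applies to every Cartan--Hadamard
manifold with property (G). We have established this property only in the
cases of Corollary \ref{C-G}. (iii) When the curvature is at most $-1$,
the expected inequality for minimal surfaces is
$|\partial M|^2\ge4\pi|M|+|M|^2$; see \cite{CG92,Ch99}. We do not obtain
the additional term.

\section{Applications to eigenvalue estimates}\label{s-ap}

For a relatively compact domain $\Omega\subset M$, let
$\lambda_1(\Omega)$ be the least Dirichlet eigenvalue of the nonnegative
Laplacian. Let $j_m$ be the first positive zero of the Bessel function
$J_{m/2-1}$, so that $j_m^2$ is this eigenvalue for the unit ball of
$\R^m$.

\begin{proposition}\label{P-fk}
Let $N$ be as in Theorem \ref{T-main}, and let $M^m\looparrowright N$,
$m\ge2$, have codimension at most $2$. Let $\Omega\subset M$ be a
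relatively compact domain such that
$$\theta:=\frac{\|\vec H\|_{L^m(\Omega)}}{m\,\omega_m^{1/m}}<1 .$$
Then
\begin{equation}\label{E-fk}
\lambda_1(\Omega)\ge(1-\theta)^2\,j_m^2\Big(\frac{\omega_m}{|\Omega|}\Big)^{2/m}.
\end{equation}
Moreover, for $1<q<m$ and $\varphi\in C_0^\infty(\Omega)$,
\begin{equation}\label{E-sob}
(1-\theta)\,\|\varphi\|_{\frac{mq}{m-q}}\le K(m,q)\,\|\nabla\varphi\|_q ,
\end{equation}
where $K(m,q)$ is the best constant in the Sobolev inequality of $\R^m$.
\end{proposition}

\begin{proof}
Let $\varphi\in C_0^\infty(\Omega)$. For almost every $t>0$, the set
$\Omega_t=\{|\varphi|\ge t\}$ is a compact submanifold with boundary.
Theorem \ref{T-main} with $f=1$, and H\"older's inequality, give
$$|\partial\Omega_t|\ge(1-\theta)\,m\,\omega_m^{1/m}|\Omega_t|^{\frac{m-1}m}.$$
Let $\varphi^*$ be the radially decreasing function on $\R^m$ which is
equimeasurable with $|\varphi|$. It is supported in a ball of volume
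$|\Omega|$. By the usual coarea argument (see \cite{Ta76}), the preceding
inequality implies
$\|\nabla\varphi\|_q\ge(1-\theta)\|\nabla\varphi^*\|_q$ for every $q>1$.
Both assertions now follow from their Euclidean counterparts.
\end{proof}

\begin{corollary}\label{C-fk}
Let $M^m$, $m\ge2$, be a minimal hypersurface of $\HH^m\times\R$, or a
minimal submanifold of a Cartan--Hadamard manifold of dimension at most
$4$. Then $\lambda_1(\Omega)$ is at least the first Dirichlet eigenvalue
of the Euclidean $m$-ball of volume $|\Omega|$, for every relatively
compact domain $\Omega\subset M$.
\end{corollary}

\noindent\textbf{Remarks.} (i) For minimal hypersurfaces of
$\HH^m\times\R$, the Busemann function argument of \cite{BCC} gives
$\lambda_1(\Omega)\ge(m-2)^2/4$, which carries no information when $m=2$.
In that dimension, Corollary \ref{C-fk} reads
$\lambda_1(\Omega)\,|\Omega|\ge\pi j_2^2$. This is the best possible
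bound in terms of the area, since round discs in vertical planes attain
it. (ii) For $q=2$, inequalities of the type \eqref{E-sob} are obtained
by a different method in \cite{CM26,OA26a}.

\end{document}
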